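\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cE}{{\cal E}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Dispersive estimates for the many-body Schr\"odinger equation with rough pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove $L^1\to L^\infty$ dispersive estimates without loss of derivatives for $N$ particles in $\R^d$, $d\ge3$, whose pair potentials have $s>(d-3)/2$ derivatives. This exponent is independent of $N$, and for $d\ge4$ it cannot be lowered. On bounded time intervals no smallness or spectral condition is needed. For short-range potentials we also find the exact rate of decay as $t\to\infty$, under a condition on the thresholds and with bound states of subsystems allowed.
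\end{abstract}

\section{Introduction and statement of results}

This paper is about the regularity that the interactions of a many-particle system must have for its Schr\"odinger group to map $L^1$ into $L^\infty$ without loss of derivatives. For a single decaying potential on $\R^d$, none is needed when $d\le3$ (see \cite{GS}, \cite{RS}, \cite{S}). In higher dimensions Journ\'e, Soffer and Sogge \cite{JSS} assumed $\widehat V\in L^1$, which costs more than $d/2$ derivatives in the Sobolev scale. Yajima's bounds for the wave operators \cite{Y1} reduce this by about one derivative. Goldberg and Visan \cite{GV} showed that the estimate can fail as $t\to0$ for $V\in C_0^k$ with $k<(d-3)/2$. Cardoso, Cuevas and Vodev \cite{CCV1} proved it for $k>(d-3)/2$ when $d=4,5$, and predicted the same exponent in all dimensions (see also \cite{CCV2}). Erdo\u gan and Green \cite{EG} reached $k=(d-3)/2$ for $d=5,7$.

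For $N$ particles the configuration space has dimension $n=d(N-1)$ and the total potential does not decay, so these results do not apply. There are smoothing and Strichartz estimates for weak interactions (\cite{IO}, \cite{H}) and local Strichartz estimates in mixed norms \cite{Y2}. The short time $L^1\to L^\infty$ bound is classical for smooth potentials \cite{Fu} and for Fourier transforms of finite measures. We show that the critical number of derivatives remains $(d-3)/2$ however many particles interact.

Let $X$ be a Euclidean space of dimension $n$. Let $\cL$ be a finite family of subspaces which contains $0$ and $X$ and is closed under sums. Write $d(a)=\dim a$, let $\pi_a$ be the orthogonal projection onto $a$, and assume that $d(a)-d(b)\ge3$ whenever $a,b\in\cL$ and $b\subsetneq a$. We consider
$$G=G_0+\sum_{0\ne c\in\cL}V_c(\pi_cx),\qquad G_0=-\Delta,\eqno{(1.1)}$$
with real-valued functions $V_c$ on $c$. We call $c\ne0$ a {\it pair} if every $b\in\cL$ either contains $c$ or meets it only at the origin. For $N$ particles of arbitrary masses in $\R^d$, $d\ge3$, the family $\cL$ is generated by the $d$-dimensional spaces of the variables $x_i-x_j$, and these are pairs. The two-body problem is the case $\cL=\{0,X\}$.

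Let $\cA(c)$ be the algebra of functions $\int_ce^{ik\cdot x}d\mu(k)$, normed by the total variation of $\mu$. We assume that
$$V_c=V'_c+V''_c,\qquad\langle x\rangle V_c'\in H^{s_c}(c),\quad s_c>\frac{d(c)-3}2,\qquad V_c''\in\cA(c).\eqno{(1.2)}$$
In $\R^3$ this includes all compactly supported potentials in $H^s$ with $s>0$, as well as the Coulomb potential. Our first result is the following.

\begin{Theorem} Under (1.2) there is a constant $C$ such that
$$\left\|e^{-itG}e^{itG_0}\right\|_{L^p\to L^p}\le Ce^{C|t|},\qquad 1\le p\le\infty,\quad t\in\R.\eqno{(1.3)}$$
In particular,
$$\left\|e^{-itG}\right\|_{L^1\to L^\infty}\le Ce^{C|t|}|t|^{-n/2},\qquad t\ne0.\eqno{(1.4)}$$
\end{Theorem}

For $d\ge4$ the exponent in (1.2) cannot be lowered: take the example of \cite{GV} as one pair potential and let the others vanish.

For large times we require in addition that $V'_c=0$ unless $c$ is a pair, and that
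$$\langle x\rangle^{\delta_c}V_c'\in H^{s_c}(c),\quad\delta_c>\max\{2,d(c)/2\},\qquad\langle x\rangle^\delta V''_c\in\cA(c),\quad\delta>2.\eqno{(1.5)}$$
For $a\in\cL$ let $G^a=-\Delta+\sum_{c\subset a}V_c$ on $L^2(a)$, with $G^0=0$ on ${\bf C}$. Let $P^a$ be the projection onto the closed span of the eigenfunctions of $G^a$. The {\it thresholds} of $G^a$ are the eigenvalues of the operators $G^b$, $b\subsetneq a$. Put $\rho=\langle x\rangle^{-n}$, and call $\lambda\in\R$ {\it regular} for $G^a$ if $\|\rho(G^a-\lambda-i\varepsilon)^{-1}\rho\|_{L^2\to L^2}$ stays bounded as $\varepsilon\downarrow0$. This takes the place of the two-body condition that zero be neither an eigenvalue nor a resonance. Finally, set
$$\kappa(a)=\min\left\{d(a)-d(b):\ b\subsetneq a,\ G^b\mbox{ has an eigenvalue}\right\}\ge3.$$
For $N$ particles $\kappa(X)=d(m-1)$, where $m\ge2$ is the least number of bound clusters, single particles included, into which the system can split.

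\begin{Theorem} Under (1.2) and (1.5) the following are equivalent.

(i) For every $a\ne0$, all thresholds of $G^a$ are regular.

(ii) For every $a\neq0$, the operator $G^a$ has finitely many eigenvalues, none of them is a threshold, and
$$\left\|e^{-itG^a}(1-P^a)\right\|_{L^1\to L^\infty}\le C|t|^{-\kappa(a)/2},\qquad|t|\ge1.\eqno{(1.6)}$$
When they hold, the left-hand side of (1.6) is at least $C^{-1}|t|^{-\kappa(a)/2}$ for large $|t|$.
\end{Theorem}

Condition (i) holds for non-negative potentials of any size, and it is generic.

\begin{prop} Assume (1.2) and (1.5).

(a) If $0\le V_c\le C\langle x\rangle^{-\delta}$ for all $c$, then (i) holds and $\|e^{-itG}\|_{L^1\to L^\infty}\le C|t|^{-n/2}$ for all $t\ne0$.

(b) Replace each $V_a$ by $V_a+\theta_a\rho^2$, choosing the real numbers $\theta_a$ in order of increasing $d(a)$. If each $\theta_a$ avoids a discrete set determined by the earlier choices, then (i) holds.
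\end{prop}

For two particles, the theorems apply in every dimension $n\ge4$ to the class ${\cal C}^k_\delta$ of \cite{CCV1} with $k>(n-3)/2$ and $\delta>n$. We do not reach the endpoint $s_c=(d(c)-3)/2$, and we do not claim that the decay required of $V'_c$ is optimal.

To prove Theorem 1.1 we remove the rough part of the potential by a similarity transformation, following the method of Friedrichs \cite{Fr}. Its building block is Yajima's formula \cite{Y1} for the first Born term as an average of reflections cut off to half-spaces. Beceanu and Schlag (\cite{B}, \cite{BS}) iterated this formula in $\R^3$, using the decay of the potential in all directions. Our substitute for that decay is the identity (3.7). It writes the product of a half-space cutoff with a function of one linear form as an average of such functions, at a cost independent of the dimension of $X$. For Theorem 1.2 we introduce a norm in which the free group behaves like the heat semigroup. We combine it with the cluster combinatorics of the Weinberg--van Winter equation \cite{W}, applied here to one long time step, and with an operator-valued Wiener lemma. Such lemmas were used for dispersive estimates in \cite{BG}.

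\section{Proof of Theorem 1.1}

Write $D=-i\nabla$ and $E(t)=e^{-itG_0}$. We identify an isometry $g$ of $X$ with the operator $f\mapsto f\circ g$. The operators $e^{i\theta}e^{ik\cdot x}g$ form a group. It is preserved by $A\mapsto E(t)AE(-t)$, because $g$ commutes with $E(t)$ and
$$E(t)e^{ik\cdot x}E(-t)=e^{-it|k|^2}e^{ik\cdot x}e^{-2itk\cdot D}.$$
Let $\cM$ be the space of operators on $L^2(X)$ whose unit ball is the closed convex hull of this group in the weak operator topology. This ball is weakly compact and closed under products. So $\cM$ is a Banach algebra, and
$$\|A\|_{L^p\to L^p}\le\|A\|_\cM=\|E(t)AE(-t)\|_\cM,\qquad\|w\|_\cM\le\|w\|_\cA.\eqno{(2.1)}$$
All seminorms used below are lower semicontinuous for weak convergence. Hence they obey the triangle inequality for weak integrals, and we use this without comment.

Let $V'=\sum V'_c$ and $V''=\sum V''_c$, and put $\|V'\|=\sum\|\langle x\rangle V'_c\|_{H^{s_c}}$, $\|V''\|=\sum\|V''_c\|_\cA$. Since $s_c+3/2>d(c)/2$, Sobolev's inequality on $c$ gives
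$$\|V'_cu\|_{L^2(X)}\le C\|V'_c\|_{H^{s_c}(c)}\|u\|_{H^{3/2}(X)}.\eqno{(2.2)}$$
Thus $G$ has domain $H^2(X)$. By (2.1), Theorem 1.1 is contained in the following.

\begin{prop} Assume (1.2), with $V''$ allowed to be complex. Then $\|e^{-itG}E(-t)\|_\cM\le Ce^{C|t|}$. Moreover, let $G_j$ be defined by potentials with $V'_{c,j}\in\cS(c)$ and $\|V'_j-V'\|+\|V''_j-V''\|\to0$. Then $\|(e^{-itG_j}-e^{-itG})E(-t)\|_\cM\to0$ for every $t$.
\end{prop}

We derive this from the next proposition, which is proved in Section 3.

\begin{prop} There is $\varepsilon_0>0$ with the following property. If the functions $V'_c\in\cS(c)$ are complex-valued and $\|V'\|\le\varepsilon_0$, then there are $\Omega,B\in\cM$ such that $\|\Omega-1\|_\cM\le1/2$, $\|B\|_\cM\le1$, $\Omega H^2\subset H^2$ and
$$(G_0+V')\Omega=\Omega G_0+B\quad\mbox{on }H^2.$$
\end{prop}

{\it Proof of Proposition 2.1.} Suppose first that $V'$ is as in Proposition 2.2. Then $G\Omega=\Omega(G_0+B_1)$, where $B_1=\Omega^{-1}(B+V''\Omega)$ and $\|B_1\|_\cM\le2+3\|V''\|$. Hence $e^{-itG}=\Omega e^{-it(G_0+B_1)}\Omega^{-1}$. Expanding the middle factor in a Dyson series and using (2.1), we get
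$$\|e^{-itG}E(-t)\|_\cM\le3e^{(2+3\|V''\|)|t|}.\eqno{(2.3)}$$

In general, we move fixed Schwartz functions from $V'_c$ and $V'_{c,j}$ to $V''_c$ and $V''_{c,j}$ so that $\|V'\|\le\varepsilon_0/4$. Put $\varepsilon_{jl}=\|V'_j-V'_l\|+\|V''_j-V''_l\|$. The propagator of $G_j+z(G_l-G_j)$ is an entire function of $z$. For large $j,l$ it obeys (2.3) uniformly in the disc $|z|\le\varepsilon_0/2\varepsilon_{jl}$. By Cauchy's formula,
$$\|(e^{-itG_j}-e^{-itG_l})E(-t)\|_\cM\le C_t\,\varepsilon_{jl}.$$
By (2.2) and Duhamel's formula, $e^{-itG_j}\to e^{-itG}$ strongly. Both assertions follow. \eproof

\section{Study of the commutator equation}

In this section we prove Proposition 2.2. Fix $0<\epsilon<1$ with $s_c>(d(c)-3)/2+2\epsilon$ for all $c$. For a function $\alpha(r)$ supported in $[1/2,2]$ put $\check\alpha(\sigma)=\int e^{ir\sigma}\alpha(r)dr$ and $\|\alpha\|=\|\check\alpha\|_{L^1}$. We have the standard bounds, for $q\in\R$,
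$$\|\alpha\|_{L^1}\le C\|\alpha\|,\quad\|e^{iqr}m\alpha\|\le C\|m\|_{C^1[1/4,4]}\|\alpha\|,\quad\|\alpha\|^2\le C\|\alpha\|_{L^2}\|\partial_r\alpha\|_{L^2}.\eqno{(3.1)}$$
For $\eta\in X$ define a function of $x$ and, when $|\eta|\ge1$, an operator by
$$v[\eta,\alpha]=\int r\alpha(r)e^{ir\eta\cdot x}dr,\qquad J[\eta,\alpha]=|\eta|^2\int\alpha(r)e^{ir\eta\cdot x}\left(r|\eta|^2+2\eta\cdot D-i\right)^{-1}dr.$$
Since $[G_0,e^{ir\eta\cdot x}]=re^{ir\eta\cdot x}(r|\eta|^2+2\eta\cdot D)$, we have
$$[G_0,J[\eta,\alpha]]=|\eta|^2v[\eta,\alpha]+iJ[\eta,r\alpha].\eqno{(3.2)}$$

Let $h(y)=e^{-y}{\bf1}_{y>0}$ and $h_{\eta,\sigma}(x)=h((\eta\cdot x-\sigma)/|\eta|^2)$. Let $g_{\eta,\sigma}$ be the reflection in the hyperplane $\eta\cdot x=\sigma$. Using $(y-i)^{-1}=i\int h(\tau)e^{-i\tau y}d\tau$ and then substituting $\sigma=\eta\cdot x-\tau|\eta|^2$, we obtain
$$J[\eta,\alpha]f(x)=i|\eta|^2\int h(\tau)\check\alpha(\eta\cdot x-\tau|\eta|^2)f(x-2\tau\eta)d\tau=i\int\check\alpha(\sigma)h_{\eta,\sigma}(x)f(g_{\eta,\sigma}x)d\sigma.\eqno{(3.3)}$$
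Split $h=h_1+h_2$ with $h_1(\tau)=h(|\eta|^2\tau)$. By the first formula in (3.3), the contribution of $h_1$ has $\cM$-norm at most $\|\alpha\|_{L^1}$. By the second, that of $h_2$ has $\cM$-norm at most $\|\alpha\|\,\|h_2\|_\cA$, and
$$\|h_2\|_\cA=\frac1{2\pi}\int\left|\frac1{1+i\theta}-\frac1{|\eta|^2+i\theta}\right|d\theta\le C\log(2|\eta|).$$
Therefore
$$\|J[\eta,\alpha]\|_\cM\le C|\eta|^\epsilon\|\alpha\|.\eqno{(3.4)}$$

Let ${\cal J}$ be the weakly closed convex hull of the operators $|\eta|^{-\epsilon}J[\eta,\alpha]g$, where $|\eta|\ge1$, $\|\alpha\|\le1$ and $g$ is an isometry. It is weakly compact, and bounded in $\cM$ by (3.4). For a bounded operator $W$, let $p(W)\in[0,\infty]$ be the least $\mu$ for which the equation
$$[G_0,\Phi]=W+B\quad\mbox{(as forms on $H^2$)}$$
has a solution with $\Phi\in\mu{\cal J}$ and $\|B\|_\cM\le\mu$. By compactness the infimum is attained, and $p$ is a weakly lower semicontinuous seminorm. Also $p(Wg)=p(W)$ and $p(W)\le\|W\|_\cM$. Using the last bound for $|\eta|\le1$, and (3.2), (3.4) for $|\eta|\ge1$, we get
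$$p(v[\eta,\alpha])\le C\langle\eta\rangle^{\epsilon-2}\|\alpha\|,\qquad\eta\in X.\eqno{(3.5)}$$
The main point is that this estimate survives multiplication by the cutoff in (3.3).

\begin{lemma} Let $|\xi|,|\eta|\ge1$ and let $\gamma$ be the angle between $\xi$ and $\eta$. Then, uniformly in $\sigma$,
$$p\left(v[\xi,\beta]h_{\eta,\sigma}\right)\le C|\eta|^\epsilon|\xi|^{2\epsilon-2}(\sin\gamma)^{\epsilon-1}\|\beta\|.\eqno{(3.6)}$$
\end{lemma}

{\it Proof.} For $r>0$, Fourier inversion gives
$$h(y)=\lim_{R\to\infty}\frac1{2\pi}\int_{-R}^R\frac{re^{ir\theta y}}{1+ir\theta}\,d\theta,\qquad y\ne0.$$
The partial integrals are uniformly bounded, because $h$ is integrable and of bounded variation. Inserting this into the definition of $v[\xi,\beta]$, we obtain, boundedly and almost everywhere,
$$v[\xi,\beta]h_{\eta,\sigma}=\lim_{R\to\infty}\frac1{2\pi}\int_{-R}^Rv\left[\xi+\frac{\theta\eta}{|\eta|^2},\beta_\theta\right]d\theta,\qquad\beta_\theta(r)=\frac{re^{-ir\theta\sigma/|\eta|^2}}{1+ir\theta}\beta(r).\eqno{(3.7)}$$
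By (3.1), $\|\beta_\theta\|\le C\langle\theta\rangle^{-1}\|\beta\|$. Apply (3.5) and put $\theta=|\eta|y$. The left-hand side of (3.6) is then at most
$$C\|\beta\|\int\left\langle\xi+y\eta/|\eta|\right\rangle^{\epsilon-2}\frac{dy}{|\eta|^{-1}+|y|}.$$
The integral over $|y|\le|\xi|/2$ is at most $C|\xi|^{\epsilon-2}\log(2|\xi||\eta|)$. The remaining part is at most
$$C|\xi|^{-1}\int\left(1+|\xi|^2\sin^2\gamma+y^2\right)^{(\epsilon-2)/2}dy\le C|\xi|^{\epsilon-2}(\sin\gamma)^{\epsilon-1}.$$
This proves (3.6). \eproof

\begin{lemma} If $V'_c\in\cS(c)$ for all $c$, then $p(V')\le C\|V'\|$, and $p(V'\Phi)\le C\|V'\|$ for every $\Phi\in{\cal J}$.
\end{lemma}

{\it Proof.} It suffices to treat one term $V=V'_c$. Write $d=d(c)$ and $s=s_c$. Take $\chi\in C_0^\infty(1/2,2)$ with $\sum_{\lambda=1,2,4,\dots}\chi(r/\lambda)=1$ for $r\ge1$. In polar coordinates on $c$,
$$V=V_{\rm low}+\sum_\lambda\int_{S^{d-1}}v[\lambda\omega,\beta_{\lambda,\omega}]\,d\omega,\qquad\beta_{\lambda,\omega}(r)=(2\pi)^{-d}\lambda^dr^{d-2}\chi(r)\widehat V(\lambda r\omega),$$
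where $\|V_{\rm low}\|_\cA\le C\|V\|_{L^2}$. The term $V_{\rm low}$ is handled by $p(W)\le\|W\|_\cM$. By Plancherel's theorem, the integrals over the sphere of $\|\beta_{\lambda,\omega}\|_{L^2}^2$ and $\|\partial_r\beta_{\lambda,\omega}\|^2_{L^2}$ are at most $C\lambda^{d-2s}\|V'\|^2$ and $C\lambda^{d+2-2s}\|V'\|^2$, respectively. So (3.1) gives
$$\sum_\lambda\lambda^{2\epsilon-2}\left(\int\|\beta_{\lambda,\omega}\|^2d\omega\right)^{1/2}\le C\sum_\lambda\lambda^{2\epsilon+(d-3)/2-s}\|V'\|\le C\|V'\|.\eqno{(3.8)}$$
Together with (3.5), this proves the first bound.

For $0\ne\eta\in X$, the angle $\gamma$ between $\omega\in c$ and $\eta$ satisfies $\sin^2\gamma\ge1-(\omega\cdot e)^2$ for some unit vector $e\in c$ independent of $\omega$. Since $d\ge3$, the integral $\int(\sin\gamma)^{2\epsilon-2}d\omega$ is therefore bounded uniformly in $\eta$. By (3.6), (3.8) and the Cauchy--Schwarz inequality,
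$$p\left((V-V_{\rm low})h_{\eta,\sigma}\right)\le C|\eta|^\epsilon\|V'\|.$$
By (3.3), the second bound holds for the generators of ${\cal J}$. It extends to ${\cal J}$ by convexity and lower semicontinuity. \eproof

{\it Proof of Proposition 2.2.} Put $\Phi_0=1$. Lemma 3.2 gives, successively for $m\ge1$, operators $\Phi_m\in(C\varepsilon_0)^m{\cal J}$ and $B_m$ with $\|B_m\|_\cM\le(C\varepsilon_0)^m$ such that
$$[G_0,\Phi_m]=-V'\Phi_{m-1}+B_m.$$
For small $\varepsilon_0$ the sums $\Omega=\sum_{m\ge0}\Phi_m$ and $B=\sum_{m\ge1}B_m$ obey the required bounds, and $[G_0,\Omega]=B-V'\Omega$ as forms on $H^2$. The right-hand side is bounded, so $\Omega H^2\subset H^2$. \eproof

\section{Proof of Theorem 1.2}

Complex conjugation reduces the theorem to $t>0$. Since $\langle x\rangle^{-\varepsilon}\in\cA$ for $\varepsilon>0$, we may assume $2<\delta<3$. We write $\langle f,f'\rangle=\int ff'$, and $A^\top$ for the transpose with respect to this bilinear form. The operator $f\mapsto\langle\psi,f\rangle\phi$ is denoted by $\phi\otimes\psi$. Operators on $L^2(a)$ also act on $L^2(X)$, as the identity in the variables of $a^\perp$.

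For a symmetric matrix $Q\ge0$ on $X$ put $E(Q)=e^{-iQD\cdot D}$. For $u\in\cS'(X)$ and for a bounded operator $A:H^2(X)\to L^2(X)$, set
$$\|u\|_*=\sup_{Q\ge0}\|E(Q)u\|_{L^\infty},\qquad\cN(A)=\sup\left\{\|Au\|_*:\ u\in H^2,\ \|u\|_*\le1\right\}.$$
We have $\|u\|_{L^\infty}\le\|u\|_*\le\|u\|_\cA$. The norm $\|\cdot\|_*$ is not increased by $E(Q)$, by isometries, by $e^{ik\cdot x}$ or by $e^{\varepsilon\Delta}$. Regularizing with $e^{\varepsilon\Delta}$, we may restrict the supremum in $\cN(A)$ to $\widehat u\in L^1$. If $A$ is bounded on $L^2$, we may also extend it to $u\in L^2$. In that case $\cN(AA')\le\cN(A)\cN(A')$ and $\cN(A)\le\|A\|_\cM$.

For a bounded operator $A$ on $L^2(a)$ we also set
$$\Theta_a(A)=\sup\,(\det\Lambda)^{1/2}\left\|E(Q)AE(\Lambda)E(Q')\right\|_{L^1(X)\to L^\infty(X)}.$$
The supremum is over $Q,Q'\ge0$ on $X$ and over positive definite $\Lambda$ on $a^\perp$, extended by zero. Then $\Theta_0(1)=(4\pi)^{-n/2}$ and $\Theta_a(A^\top)=\Theta_a(A)$. The definitions give
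$$\|A\|_{L^1(a)\to L^\infty(a)}\le C\Theta_a(A),\qquad\Theta_a(A_1AA_2)\le\cN(A_1)\Theta_a(A)\cN(A_2^\top).\eqno{(4.1)}$$
For $b\subset a$ write $E_{ab}(t)=E(t(\pi_a-\pi_b))$. If $A$ acts on $L^2(b)$, then
$$\Theta_a(AE_{ab}(t))\le t^{-(d(a)-d(b))/2}\,\Theta_b(A).\eqno{(4.2)}$$
In particular, Proposition 2.1 applied on $a$ gives
$$\cN(e^{-itG^a})\le Ce^{Ct},\qquad\Theta_a(e^{-itG^a})\le Ce^{Ct}t^{-d(a)/2}.\eqno{(4.3)}$$

For functions and operators on $a$ we will need the bounds
$$\cN(\phi\otimes\psi)\le\|\phi\|_\cA\|\psi\|_{L^1},\qquad|\langle f,Af'\rangle|\le\cN(A)\|f\|_{L^1}\|f'\|_\cA.\eqno{(4.4)}$$
For the first, put $u_y(x)=u(y+\pi x)$, where $y\in a$ and $\pi=1-\pi_a$. Then $E(Q)u_y=(E(\pi Q\pi)u)_y$, so $\|u_y\|_*\le\|u\|_*$, and $(\phi\otimes\psi)u=\phi\int\psi(y)u_y\,dy$. For the second, apply $A$ to the product of $f'$ with a Gaussian on $a^\perp$.

\begin{lemma} Let $Q_0\ge0$, $z\in c$, $r>0$, and let $q_j$ be the eigenvalues of $\pi_cQ_0|_c$. Then
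$$\cN\left(E(Q_0)e^{-|\pi_cx-z|^2/4r}\right)\le\prod_j\left(1+q_j^2/r^2\right)^{-1/4}.$$
\end{lemma}

{\it Proof.} We may take $z=0$. Let $Q\ge Q_0$, $Q_c=\pi_cQ|_c$ and $\widehat u\in L^1$. Writing the Gaussian as a Fourier integral, we find that the value of $E(Q)(e^{-|\pi_cx|^2/4r}u)$ at $y$ is
$$(2\pi)^{-n}\det(1+iQ_c/r)^{-1/2}\int\widehat u(\xi)\,e^{iy\cdot\xi-iQ\xi\cdot\xi}\,e^{-(r+iQ_c)^{-1}w\cdot w/4}\,d\xi,\qquad w=\pi_c(y-2Q\xi).$$
Here $(r+iQ_c)^{-1}=M_1-iM_2$, with $M_1>0$ and $M_2=Q_c(r^2+Q_c^2)^{-1}$. The factor $e^{-M_1w\cdot w/4}$ is an average of unimodular plane waves in $\xi$ with respect to a probability measure. The factor $e^{iM_2w\cdot w/4}$ contributes another plane wave and changes $Q$ into
$$Q'=Q-Q\pi_cM_2\pi_cQ=Q^{1/2}\left(1-Q^{1/2}\pi_cM_2\pi_cQ^{1/2}\right)Q^{1/2}.$$
The matrix subtracted from $1$ has norm $\|M_2Q_c\|<1$, so $Q'\ge0$. The value at $y$ is therefore bounded by $|\det(1+iQ_c/r)|^{-1/2}\|E(Q')u\|_{L^\infty}$. The eigenvalues of $Q_c$ dominate the $q_j$, and the lemma follows. \eproof

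Call a function $\phi$ on $a$ {\it rapidly decreasing} if $x^\alpha\phi\in L^2\cap\cA(a)$ for all $\alpha$.

\begin{lemma} Let $b\subsetneq a$, $c\subset a$, $c\not\subset b$, and let $\phi,\psi$ be rapidly decreasing on $a$. Then
$$\cN(E_{ab}(t)V_c)+\cN(E_{ab}(t)\,\phi\otimes\psi)\le Ct^{-\delta/2},\qquad t\ge1.\eqno{(4.5)}$$
\end{lemma}

{\it Proof.} The matrix $\pi_c(\pi_a-\pi_b)|_c$ has kernel $c\cap b$, so its rank is $d(b+c)-d(b)\ge3$. We have $\langle x\rangle^{-\delta}=C\int_0^\infty e^{-\langle x\rangle^2/4r}r^{-1-\delta/2}dr$, and Lemma 4.1 gives
$$\cN\left(E_{ab}(t)\langle\pi_cx\rangle^{-\delta}\right)\le C\int_0^\infty(1+t/r)^{-3/2}r^{-1-\delta/2}dr=Ct^{-\delta/2}.$$
This handles $V''_c$. With $c=a$ and (4.4), it also handles $\phi\otimes\psi$. If $V_c'\ne0$, then $c$ is a pair, so the matrix is invertible, and $V'_c\in L^1(c)$. Lemma 4.1 then gives
$$\cN\left(E_{ab}(t)(e^{r\Delta}V'_c)\right)\le C\|V'_c\|_{L^1}t^{-d(c)/2}$$
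uniformly in $r$. Let $r\to0$, using (2.2). \eproof

Put $\nu(a)=0$ if $G^a$ has an eigenvalue, and $\nu(a)=\kappa(a)$ otherwise. Assuming (i), we prove by induction on $d(a)$ that $G^a$ has finitely many eigenvalues and that
$$\cN(e^{-itG^a})\le C\quad(t\ge0),\qquad\Theta_a(e^{-itG^a})\le Ct^{-\nu(a)/2}\quad(t\ge1).\eqno{(4.6)}$$
This is trivial for $a=0$. The inductive step rests on the following proposition, proved in Section 5.

\begin{prop} Let $a\ne0$ and suppose that (4.6) holds for all $b\subsetneq a$. Let $(H,P)$ be either $(G^a-i\rho^2,0)$ or $(G^a,P^a)$. In the second case suppose that $P^a$ has finite rank and that its range consists of rapidly decreasing functions. If
$$\sup_{{\rm Im}\,z>0}\left\|\rho(H-z)^{-1}(1-P)\rho\right\|_{L^2\to L^2}<\infty,\eqno{(4.7)}$$
then $\cN(e^{-itH})\le C$ for $t\ge0$, and $\Theta_a(e^{-itH}(1-P))\le Ct^{-\kappa(a)/2}$ for $t\ge1$.
\end{prop}

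We also use the following results of Mourre theory, due to Perry, Sigal and Simon \cite{PSS}, Froese and Herbst \cite{FH}, and Agmon, Herbst and Skibsted \cite{AHS}.

\begin{prop} Suppose that each $\langle x\rangle^2V_c$ is compact from $H^2(c)$ to $L^2(c)$. Let $\lambda\in\R$ lie outside the closure of the set of thresholds of $G^a$, and let $P_\lambda$ be the projection onto $\ker(G^a-\lambda)$. Then:

(a) Near $\lambda$ there are finitely many eigenvalues, counted with multiplicity.

(b) Every $\psi\in\ker(G^a-\lambda)$ satisfies $e^{\varepsilon|x|}\psi\in L^2$ for some $\varepsilon>0$.

(c) The operator $\rho(G^a-z)^{-1}(1-P_\lambda)\rho$ is uniformly bounded for $z$ near $\lambda$ with ${\rm Im}\,z>0$.

If moreover $V_c=O(\langle x\rangle^{-\delta})$, $\delta>2$, for all $c$, then $G^a$ has no positive eigenvalues.
\end{prop}

The conditions on $x\cdot\nabla V_c$ and $(x\cdot\nabla)^2V_c$ in those papers are conditions on forms, and they follow from the stated hypothesis by integration by parts. The hypothesis holds by (1.5) and (2.2).

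The eigenfunctions in (b) are rapidly decreasing. Indeed, $\langle D\rangle^{-3/2}V_c$ is bounded on ${\cal F}L^q$ for $1\le q\le2$. For $V''_c$ this is clear. For $V'_c$ it follows from (2.2) when $q=2$, from the Cauchy--Schwarz bound $\sup_\xi\int_c|\widehat{V'_c}(\eta)|\langle\xi+\eta\rangle^{-3/2}d\eta<\infty$ when $q=1$, and by interpolation in between. Suppose that $x^\alpha\psi\in{\cal F}L^q$ for all $\alpha$. The equation
$$(1-\Delta)x^\alpha\psi=\Big(1+\lambda-\sum V_c\Big)x^\alpha\psi-[\Delta,x^\alpha]\psi$$
then shows that $\langle D\rangle^{1/2}x^\alpha\psi\in{\cal F}L^q$. By H\"older's inequality we may increase $1/q$ by up to $1/3n$, so we pass from $q=2$ to $q=1$ in finitely many steps.

\medskip
{\it Proof that (i) implies (ii).} Assume the induction hypothesis for all $b\subsetneq a$, and put $B(z)=\rho(G^a-i\rho^2-z)^{-1}\rho$. If $u=(G^a-i\rho^2-z)^{-1}\rho f$ and ${\rm Im}\,z>0$, taking imaginary parts gives $\|\rho u\|^2\le\|f\|\,\|\rho u\|$. Thus $\|B(z)\|\le1$, and Proposition 4.3 applies to $H=G^a-i\rho^2$. As $\rho\in L^2(a)$, the operators $\rho e^{-itH}\rho$, $t>0$, are compact, with norm at most $C\langle t\rangle^{-3/2}$. Since
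$$B(z)=i\int_0^\infty e^{itz}\rho e^{-itH}\rho\,dt,$$
the function $B(z)$ extends to ${\rm Im}\,z\ge0$, is norm continuous and compact-valued there, and tends to zero at infinity. For real $\theta$ and ${\rm Im}\,z>0$, the resolvent identity gives
$$\left(1+(\theta+i)B(z)\right)^{-1}=1-(\theta+i)\rho(G^a+\theta\rho^2-z)^{-1}\rho.\eqno{(4.8)}$$

Take $\theta=0$. By (4.8), a real $\lambda$ is regular if and only if $1+iB(\lambda)$ is invertible. In that case $\rho(G^a-z)^{-1}\rho$ is bounded for all $z$ near $\lambda$. It is also bounded for large $|z|$. So the non-regular points form a compact set. This set contains all eigenvalues, and by (i) it contains none of the finitely many thresholds. Proposition 4.4 now shows that $P^a$ has finite rank, that the eigenfunctions are rapidly decreasing, and that (4.7) holds for $(G^a,P^a)$.

Proposition 4.3 and (4.1) give (1.6). For $t\ge1$ we have $\Theta_a(e^{-itG^a}P^a)\le\cN(e^{-i(t-1)G^a}P^a)\Theta_a(e^{-iG^a})\le C$. So (4.6) holds for $a$, and the induction is complete.

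\medskip
{\it Proof that (ii) implies (i).} By (1.6), $\|\rho e^{-itG^a}(1-P^a)\rho\|\le C\langle t\rangle^{-3/2}$, and integration in $t$ gives (4.7). The remaining part $(G^a-z)^{-1}P^a$ is bounded near each threshold.

\medskip
{\it Proof of the lower bound.} Choose $b\subsetneq a$ with $d(a)-d(b)=\kappa(a)$ and a normalized eigenfunction $\psi$ of $G^b$, with eigenvalue $\lambda$. Let $\phi$ be a normalized Schwartz function on $a\ominus b$, and put $u(t)=e^{-it\lambda}\psi\,e^{it\Delta}\phi$. The channel wave operators exist by Cook's method (see Chapter 6 of \cite{DG}), so there is $f=(1-P^a)f$ with $\|e^{-itG^a}f-u(t)\|_{L^2}\to0$. For a large fixed $R$ and all $t\ge1$, the $L^2$ norm of $u(t)$ on the set $\{|\pi_bx|\le R,\ |x-\pi_bx|\le Rt\}$ is at least $3/4$. Take $f_1\in L^1\cap L^2$ with $\|f-f_1\|_{L^2}\le1/4$. For large $t$, the function $e^{-itG^a}(1-P^a)f_1$ has $L^2$ norm at least $1/4$ on this set, whose volume is $Ct^{\kappa(a)}$. This gives the lower bound. \eproof

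{\it Proof of Proposition 1.3.} We follow the same induction.

(a) No $G^b$ with $b\ne0$ has an eigenvalue, by positivity and Proposition 4.4. So $0$ is the only threshold and $\kappa(a)=d(a)$. By Hardy's inequality, $\rho(G^a+\varepsilon)^{-1}\rho\le\rho(-\Delta+\varepsilon)^{-1}\rho$ is bounded as $\varepsilon\downarrow0$. By (4.8) and continuity, $1+iB(0)$ is invertible. Thus $0$ is regular, and the estimate follows from (1.4) and (1.6).

(b) The thresholds of $G^a+\theta\rho^2$ are finite in number and independent of $\theta$. By (4.8), a threshold $\lambda$ fails to be regular only if $-(\theta+i)^{-1}$ is an eigenvalue of the compact operator $B(\lambda)$. This excludes a discrete set of $\theta$. \eproof

\section{Proof of Proposition 4.3}

In the first case we regard $-i\rho^2$ as a part of $V''_a$, so that Proposition 2.1, (4.3) and (4.5) still apply. Write $\kappa=\kappa(a)$, $U(t)=e^{-itH}$ and $V^b=\sum_{c\subset b}V_c$. For $b\subsetneq a$ put $U_b(t)=e^{-itG^b}E_{ab}(t)$. These operators equal their transposes and preserve $H^2(X)$. Since $d(a)-d(b)+\nu(b)\ge\kappa$, the bounds (4.2) and (4.6) give
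$$\cN(U_b(t))\le C\quad(t\ge0),\qquad\Theta_a(U_b(t))\le Ct^{-\kappa/2}\quad(t\ge1).\eqno{(5.1)}$$
Define numbers $\mu_b$, $b\subsetneq a$, by downward recursion from the conditions
$$\sum_{b:\ e\subset b\subsetneq a}\mu_b=1\qquad\mbox{for all }e\in\cL,\ e\subsetneq a.\eqno{(5.2)}$$
With $L\ge1$ to be chosen below, set
$$S_k=\sum_b\mu_bU_b(kL),\qquad S=S_1,\qquad T=U(L)(1-P),\qquad Z=T-S.$$
Then $S_0=1$, and $S$, $T$, $Z$ equal their transposes. We first estimate the powers of $S$ and then treat $Z$ as a perturbation.

We will use the following remark twice. Put $\varepsilon_1=2^{-n/2-1}$, and let $m_k\ge0$ be a bounded sequence such that
$$m_k\le Ck^{-\kappa/2}+\varepsilon_1\sup_{i\ge k/2}m_i\qquad\mbox{for large }k.\eqno{(5.3)}$$
Then $m_k=O(k^{-\kappa/2})$, because $M(r)=r^{\kappa/2}\sup_{k\ge r}m_k$ satisfies $M(r)\le C+M(r/2)/2$ for large $r$.

\begin{lemma} If $L$ is large enough, then $\cN(S^k)\le C$ and $\Theta_a(S^k)\le Ck^{-\kappa/2}$ for $k\ge1$. Moreover,
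$$\sum_k\cN(S^kZ)<\infty,\qquad\sum_k\cN(S^k\,\phi\otimes\psi)<\infty\quad(\phi,\psi\in\cS(a)).\eqno{(5.4)}$$
\end{lemma}

{\it Proof.} For $b,b'\subsetneq a$, let $b\wedge b'$ be the largest member of $\cL$ contained in $b\cap b'$. By (5.2) and downward induction on $e\subset b'$, the sum of the $\mu_b$ with $b\wedge b'=e$ is $1$ if $e=b'$ and $0$ otherwise. Hence $\sum_b\mu_bU_{b\wedge b'}(L)=U_{b'}(L)$, and
$$\cE_k:=S_kS-S_{k+1}=\sum_{b,b'}\mu_b\mu_{b'}U_{b'}(kL)\left(U_b(L)-U_{b\wedge b'}(L)\right).$$
With $e=b\wedge b'$, Duhamel's formula reads
$$U_b(L)-U_e(L)=-i\int_0^LU_e(\tau)(V^b-V^e)U_b(L-\tau)\,d\tau.$$
Every $c$ occurring in $V^b-V^e$ satisfies $c\not\subset b'$. Furthermore,
$$U_{b'}(kL)U_e(\tau)V_c=e^{-ikLG^{b'}}e^{-i\tau G^e}E_{b'e}(\tau)\,E_{ab'}(kL+\tau)V_c.$$
By (4.5) and (4.6), $\cN(\cE_k)\le C\int_{kL}^{(k+1)L}\tau^{-\delta/2}d\tau$ for $k\ge1$, with $C$ independent of $L$. Also $\cE_0=0$. We fix $L$ so large that $\sum_k\cN(\cE_k)\le\varepsilon_1$.

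Telescoping gives, for $0\le l\le k$,
$$S^k=S_lS^{k-l}+\sum_{j<l}\cE_jS^{k-1-j}.\eqno{(5.5)}$$
Taking $l=k$ and using (5.1), we get $\cN(S^k)\le C$. Hence $m_k=\Theta_a(S^k)$ is bounded for $k\ge1$. Taking $l=\lfloor k/2\rfloor$ and using (4.1) and (5.1), we get (5.3), which proves the decay.

The case $l=k$ also gives $\sum_k\cN(S^kA)\le2\sum_k\cN(S_kA)$ whenever $\cN(A)<\infty$. For $A=\phi\otimes\psi$ with $\phi,\psi$ rapidly decreasing, the last sum is finite by (4.5). For $A=Z$ we write
$$S_kZ=\left(S_kU(L)-S_{k+1}\right)-\cE_k-S_kU(L)P.$$
The last two terms are summable by what precedes. The first equals
$$-i\sum_b\mu_b\int_0^LU_b(kL+\tau)(V^a-V^b)U(L-\tau)\,d\tau,$$
which is $O(k^{-\delta/2})$ in the norm $\cN$ by (4.3), (4.5) and (4.6). \eproof

\begin{lemma} For all $k,l\ge0$, the operator $S^kZS^lZ$ is a limit in the norm $\cN$ of finite sums of operators $\phi\otimes\psi$ with $\phi,\psi\in\cS(a)$.
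\end{lemma}

{\it Proof.} By (4.4) and expansion in Hermite functions, it suffices to approximate by operators with kernel in $\cS(a\times a)$. Under (1.5), Schwartz functions approximate $V'_c$ and $V''_c$ in the norms of Proposition 2.1. So we may replace $U(L)$ and the $U_b(L)$ by the propagators for potentials $V_c\in\cS(c)$. Their Dyson series converge in $\cN$, and we may treat them term by term. By (4.4) we may also replace $U(L)P$ by an operator with Schwartz kernel. A product containing this factor has a Schwartz kernel, since the Dyson terms and their transposes preserve $\cS(a)$.

It remains to consider products in which both factors $Z$ are replaced by $U(L)-S$. By (5.2), the Dyson series of $U(L)-S$ consists exactly of those terms of $U(L)$ whose potentials $V_{c_1},V_{c_2},\dots$ satisfy $c_1+c_2+\dots=a$. So we have to treat integrals, over bounded sets of $(t_1,\dots,t_m)$, of
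$$\Pi=V_{c_1}(\ell_1)\cdots V_{c_m}(\ell_m),\qquad\ell_j=\pi_{c_j}(x-2t_jD),$$
followed by a fixed free propagator. The indices contain two disjoint groups, in each of which the $c_j$ span $a$.

If $t_j=0$ in one group and $t_j=1$ in the other, the components of the $\ell_j$ span all linear forms in $(x,D)$ on $a$. They therefore do so for all $(t_1,\dots,t_m)$ outside the zero set of a non-zero polynomial. For such times, consider the linear span of all products $w_1(\ell_1)\cdots w_m(\ell_m)$ with $w_j\in\cS(c_j)$. The commutator of a linear form with $w_j(\ell_j)$ replaces $w_j$ by a directional derivative, and a component of $\ell_j$ can be absorbed into $w_j$. So this span is stable under left and right multiplication by $x$ and $D$. It consists of bounded operators. Hence $\Pi$ has a Schwartz kernel, with bounds locally uniform away from the zero set. A neighbourhood of the zero set of small measure contributes little in $\cN$, since the integrand is bounded in that norm. \eproof

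We now work with formal power series in $\zeta$. Their coefficients lie in the completion ${\cal B}$ of the algebra of bounded operators on $L^2(a)$ with finite norm $\cN$. Call a series {\it summable} if the norms of its coefficients have a finite sum, and {\it bounded} if it converges to a bounded function on $|\zeta|<1$. Put
$$\cR=(1-\zeta T)^{-1},\qquad\cR_0=(1-\zeta S)^{-1},\qquad K=\zeta\cR_0Z,\qquad Y=(1-K)^{-1}.$$
Since $1-\zeta T=(1-\zeta S)(1-K)$, we have
$$\cR=Y\cR_0,\qquad Y=1+\zeta\cR Z.\eqno{(5.6)}$$

\begin{lemma} For $\psi,\psi'\in\cS(a)$, the scalar series $\langle\psi,\cR\psi'\rangle$ is bounded.
\end{lemma}

{\it Proof.} Let $\varphi(t)=\langle\psi,U(t)(1-P)\psi'\rangle$. For ${\rm Im}\,z>0$,
$$\int_0^\infty e^{izt}\varphi(t)\,dt=-i\langle\psi,(H-z)^{-1}(1-P)\psi'\rangle.$$
This is bounded by (4.7). It also equals $i\varphi(0)/z+O(|z|^{-2})$ for large $|z|$, because
$$(H-z)^{-1}=-z^{-1}-z^{-2}H+z^{-2}H(H-z)^{-1}H$$
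and $\rho^{-1}H\psi,\ \rho^{-1}H\psi'\in L^2$. So $\varphi_1(t)=\varphi(t)-\varphi(0)e^{-t}$, extended by zero to $t<0$, is continuous and has a transform which is $O(\langle z\rangle^{-2})$. By Poisson's summation formula, $\sum_{k\ge0}e^{izkL}\varphi_1(kL)$ is bounded uniformly in ${\rm Im}\,z>0$. With $\zeta=e^{izL}$, this sum differs from $\langle\psi,\cR\psi'\rangle$ by a bounded function. \eproof

\begin{lemma} We have $\sum_k\cN(T^kZ)<\infty$.
\end{lemma}

{\it Proof.} By (5.4), $K$ is summable. By Lemma 5.2 we can write $K^2=K_1+F$, where the norms of the coefficients of $K_1$ sum to less than $1/2$ and
$$F=\sum_{j=1}^m\zeta^{k_j}\phi_j\otimes\psi_j,\qquad\phi_j,\psi_j\in\cS(a),\quad k_j\ge1.$$
Then $\Xi=(1-K_1)^{-1}$ is summable. From $(1-K^2)Y=Y(1-K^2)=1+K$ we get
$$Y=\Xi(1+K)+\Xi FY=(1+K)\Xi+YF\Xi.\eqno{(5.7)}$$

Let $\Psi=\psi\otimes\psi'$ with $\psi,\psi'\in\cS(a)$ non-zero. By (5.6) and (5.7),
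$$\cR\Psi=\Xi(1+K)\cR_0\Psi+\Xi F\cR\Psi.$$
The first term is summable by (5.4), and the second is bounded by Lemma 5.3. So $Z\cR\Psi$ is bounded. By (4.4) and transposition, $\langle\psi,\cR Z\phi\rangle=\langle\phi,Z\cR\psi\rangle$ is bounded for all $\phi,\psi\in\cS(a)$. In view of (5.6), $FYF$ is bounded. By (5.7), so is
$$Y=\Xi(1+K)+\Xi F(1+K)\Xi+\Xi FYF\Xi.$$

Thus $1-K(\zeta)$ is continuous on the closed unit disc and has a uniformly bounded inverse in the interior. It is therefore invertible in ${\cal B}$ on the unit circle as well. The theorem of Bochner and Phillips \cite{BP} states that if an absolutely convergent Fourier series with values in a unital Banach algebra is invertible at every point, then its inverse has an absolutely convergent Fourier series. Hence $Y$ is summable, and the lemma follows from (5.6). \eproof

We can now complete the proof of Proposition 4.3. The series $\cR=Y\cR_0$ is the product of a summable series and a series with bounded coefficients. So $\cN(T^k)\le C$, and by (4.3) the sequence $m_k=\Theta_a(T^k)$, $k\ge1$, is bounded.

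For fixed $j$, the identity $S^j=T^j-\sum_{i<j}T^iZS^{j-1-i}$ and Lemma 5.4 show that $\cN(T^qS^jZ)\to0$ as $q\to\infty$. By (5.4) and dominated convergence, we can fix $q$ such that $\sum_j\cN(T^qS^jZ)\le\varepsilon_1$. For $k\ge4q+4$ and $l=\lfloor k/4\rfloor$, telescoping gives
$$T^k=T^qS^lT^{k-q-l}+\sum_{j<l}T^qS^jZ\,T^{k-q-1-j}.$$
In the sum, $k-q-1-j\ge k/2$. By (4.1) and Lemma 5.1, the sequence $m_k$ satisfies (5.3). Therefore $\Theta_a(T^k)\le Ck^{-\kappa/2}$.

Finally, for $t\ge L$ and $k=\lfloor t/L\rfloor$ we have $U(t)(1-P)=U(t-kL)T^k$. By (4.4), $\cN(U(t)P)\le C$. Both assertions of Proposition 4.3 now follow from (4.1) and (4.3). \eproof

\begin{thebibliography}{99}
\frenchspacing

\bibitem{AHS} S. Agmon, I. Herbst and E. Skibsted, {\it Perturbation of embedded eigenvalues in the generalized $N$-body problem}, Comm. Math. Phys. {\bf122} (1989), 411--438.

\bibitem{B} M. Beceanu, {\it Structure of wave operators for a scaling-critical class of potentials}, Amer. J. Math. {\bf136} (2014), 255--308.

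\bibitem{BG} M. Beceanu and M. Goldberg, {\it Schr\"odinger dispersive estimates for a scaling-critical class of potentials}, Comm. Math. Phys. {\bf314} (2012), 471--481.

\bibitem{BS} M. Beceanu and W. Schlag, {\it Structure formulas for wave operators}, Amer. J. Math. {\bf142} (2020), 751--807.

\bibitem{BP} S. Bochner and R. S. Phillips, {\it Absolutely convergent Fourier expansions for non-commutative normed rings}, Ann. of Math. {\bf43} (1942), 409--418.

\bibitem{CCV1} F. Cardoso, C. Cuevas and G. Vodev, {\it Dispersive estimates for the Schr\"odinger equation in dimensions four and five}, arXiv:0802.1987.

\bibitem{CCV2} F. Cardoso, C. Cuevas and G. Vodev, {\it High frequency dispersive estimates for the Schr\"odinger equation in high dimensions}, arXiv:0911.1611.

\bibitem{DG} J. Derezi\'nski and C. G\'erard, {\it Scattering theory of classical and quantum $N$-particle systems}, Springer, 1997.

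\bibitem{EG} M. B. Erdo\u gan and W. R. Green, {\it Dispersive estimates for the Schr\"odinger equation for $C^{(n-3)/2}$ potentials in odd dimensions}, Int. Math. Res. Not. (2010), 2532--2565.

\bibitem{Fr} K. O. Friedrichs, {\it Perturbation of spectra in Hilbert space}, Amer. Math. Soc., 1965.

\bibitem{FH} R. Froese and I. Herbst, {\it Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. {\bf87} (1982), 429--447.

\bibitem{Fu} D. Fujiwara, {\it A construction of the fundamental solution for the Schr\"odinger equation}, J. Analyse Math. {\bf35} (1979), 41--96.

\bibitem{GS} M. Goldberg and W. Schlag, {\it Dispersive estimates for Schr\"odinger operators in dimensions one and three}, Comm. Math. Phys. {\bf251} (2004), 157--178.

\bibitem{GV} M. Goldberg and M. Visan, {\it A counterexample to dispersive estimates for Schr\"odinger operators in higher dimensions}, Comm. Math. Phys. {\bf266} (2006), 211--238.

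\bibitem{H} Y. Hong, {\it Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions}, Discrete Contin. Dyn. Syst. {\bf37} (2017), 5355--5365.

\bibitem{IO} R. J. Iorio and M. O'Carroll, {\it Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. {\bf27} (1972), 137--145.

\bibitem{JSS} J.-L. Journ\'e, A. Soffer and C. D. Sogge, {\it Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. {\bf44} (1991), 573--604.

\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, {\it Spectral analysis of $N$-body Schr\"odinger operators}, Ann. of Math. {\bf114} (1981), 519--567.

\bibitem{RS} I. Rodnianski and W. Schlag, {\it Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. {\bf155} (2004), 451--513.

\bibitem{S} W. Schlag, {\it Dispersive estimates for Schr\"odinger operators in dimension two}, Comm. Math. Phys. {\bf257} (2005), 87--117.

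\bibitem{W} S. Weinberg, {\it Systematic solution of multiparticle scattering problems}, Phys. Rev. {\bf133} (1964), B232--B256.

\bibitem{Y1} K. Yajima, {\it The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan {\bf47} (1995), 551--581.

\bibitem{Y2} K. Yajima, {\it Existence and regularity of propagators for multi-particle Schr\"odinger equations in external fields}, arXiv:1508.05724.

\end{thebibliography}

\end{document}
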